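\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\NN}{{\mathbb{N}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cJ}{{\mathcal{J}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Explicit non-QUE ergodic surfaces]{Explicit ergodic surfaces that are not quantum unique ergodic, and the sharpness of Shnirelman's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Eigenfunctions, quantum unique ergodicity, rate of quantum ergodicity, bouncing ball modes, Weyl remainder}
\subjclass[2020]{58J51, 35P20, 37D25}

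\begin{abstract}
On every closed orientable surface we construct a smooth metric whose geodesic flow is Bernoulli and whose Laplacian is not quantum unique ergodic (QUE). The construction is explicit, and no set of parameters has to be discarded. It also gives an ergodic Riemannian billiard that is not QUE, and a family of ergodic partially rectangular surfaces that is non-QUE for \emph{every} length of the rectangular part.

The exceptional eigenfunctions concentrate entirely on a set of measure zero, and their proportion among all eigenfunctions can be made to tend to zero as slowly as one wishes. So on surfaces neither the quantum ergodicity theorem nor the $o(\lambda)$ remainder in Weyl's law holds with any rate, even for Bernoulli flows.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a compact Riemannian surface, and let $(u_j)$ be an orthonormal basis of eigenfunctions of the positive Laplacian, $\Delta u_j=\lambda_j^2u_j$. Write $N(\lambda)=\#\{j\mid\lambda_j\le\lambda\}$. A \emph{quantum limit} is a measure $\mu$ on the cosphere bundle $S^*M$ such that, along some subsequence,
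$$
\langle Au_j,u_j\rangle\to\int_{S^*M}\sigma(A)\,d\mu
$$
for all pseudodifferential operators $A$ of order zero. If the geodesic or billiard flow is ergodic, then the quantum ergodicity theorem \cite{S}, \cite{Z1}, \cite{CdV2}, \cite{ZZ} provides a subsequence of density one whose quantum limit is normalized Liouville measure. The Laplacian is \emph{quantum unique ergodic} (QUE) if there is no other quantum limit. The theorem leaves two questions open. On which ergodic surfaces are there exceptional eigenfunctions? And how many of them can there be?

In negative curvature there should be none, according to a conjecture of Rudnick and Sarnak \cite{RS}, which Lindenstrauss \cite{L} proved for Hecke eigenfunctions on compact arithmetic surfaces. Ergodicity alone is not enough. Hassell, with an appendix by Hassell and Hillairet \cite{H}, considered partially rectangular surfaces $X_t$, which contain a flat rectangle or cylinder of length $t$. Examples are the stadium and the surfaces of Donnelly \cite{D}. He showed that $X_t$ is non-QUE for almost every $t$. Recently Li and Liu \cite{LL} proved that equidistribution fails in physical space for almost every stadium, and Li and Zworski \cite{LZ} obtained complete concentration on the bouncing ball orbits for almost every stretched stadium. All these proofs average over the parameter, and they do not identify any particular surface as non-QUE.

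On the second question, Zelditch \cite{Z2} proved quantum ergodicity with a logarithmic rate in negative curvature. B\"acker, Schubert and Stifter \cite{BSS} argued, from an adiabatic approximation, that suitable ergodic billiards have $N(\lambda)^\delta$ bouncing ball modes with $\delta$ close to $1$. For certain quantized maps of the torus, which are QUE, Marklof and Rudnick \cite{MR} showed that the convergence can be arbitrarily slow.

Our main result gives explicit examples in which the exceptional eigenfunctions have nearly positive density.

\begin{theorem}\label{main}
Every closed orientable surface carries a $C^\infty$ metric, described in Section~\ref{surfaces}, with the following properties. The geodesic flow is Bernoulli, and in particular ergodic. There is a closed invariant set $BB\subset S^*M$ of measure zero such that every orthonormal eigenbasis has a subsequence $(u_j)_{j\in\cJ}$, all of whose quantum limits are supported on $BB$, with
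\begin{equation}\label{count}
\#\{j\in\cJ\mid\lambda_j\le\lambda\}\ge c\,\frac{N(\lambda)}{\sqrt{\log\lambda}}
\end{equation}
for some $c>0$ and all large $\lambda$. The same properties hold for
\begin{enumerate}
\item[(a)] every member $X_t$, $t>0$, of a family of closed partially rectangular surfaces;
\item[(b)] the billiard flow, and both the Dirichlet and the Neumann Laplacian, of a smooth metric with geodesic boundary on the closed disc.
\end{enumerate}
\end{theorem}

The surfaces in (a) contain a negatively curved part whose metric is arbitrary. By uniformization, (b) is a circular membrane with a smooth positive density.

The construction involves one flat function, which for Theorem~\ref{main} is $e^{-1/\phi^2}$. Taking a flatter one, we find that `density one' in the quantum ergodicity theorem cannot be improved at all.

\begin{theorem}\label{norate}
Let $\varepsilon(\lambda)$ be any positive function tending to zero. The metrics in Theorem~\ref{main} can be chosen so that, for all large $\lambda$,
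$$
\#\{j\in\cJ\mid\lambda_j\le\lambda\}\ge\varepsilon(\lambda)N(\lambda),
$$
and, for a fixed $f\in C^\infty(M)$ and every orthonormal eigenbasis,
$$
\frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}\Big|\int_Mf|u_j|^2-\frac1{|M|}\int_Mf\Big|^2\ge\varepsilon(\lambda).
$$
For the closed surfaces we have in addition
$$
\sup_{\mu\le\lambda}\Big|N(\mu)-\frac{|M|}{4\pi}\mu^2\Big|\ge\varepsilon(\lambda)\lambda .
$$
\end{theorem}

The last quantity is $o(\lambda)$ on any closed ergodic surface, by the theorem of Duistermaat and Guillemin \cite{DG}. So that theorem is also sharp in this class.

Let us compare the method with that of \cite{H}. A quasimode gives information about eigenfunctions only if there are not too many eigenvalues near its energy \cite{Z3}. The stadium has a bounded number of bouncing ball quasimodes in an energy window of bounded length. One therefore needs a bounded number of eigenvalues in such a window, and this is known only on average over $t$. We instead design the surface so that a single bounded window holds more than $\lambda/\log\lambda$ quasimodes, by a factor tending to infinity. They then outnumber everything that the rest of phase space can contribute, and this can be checked on a fixed surface by propagating waves for a logarithmic time. The main task is to make so degenerate a family of closed geodesics compatible with ergodicity.

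Several ingredients are borrowed. That periodic geodesics produce clusters of eigenvalues goes back to \cite{DG}, Weinstein \cite{We} and Colin de Verdi\`ere \cite{CdV1}. Zelditch showed that an \emph{open} set of periodic orbits rules out quantum ergodicity (see his appendix to \cite{MO}), and our surfaces can be viewed as an ergodic limiting case. The upper bound in Section~\ref{proof} is a microlocal form of the logarithmic Weyl remainders of B\'erard \cite{Be}, Volovoy \cite{V} and Canzani--Galkowski \cite{CG}. Ergodic surfaces with caps of revolution are due to Donnay \cite{Do} and Burns--Gerber \cite{BG2}, using the invariant cones of Wojtkowski \cite{Wo}. Our scatterers resemble Knauf's regularized Coulomb centres \cite{Kn}, and the resulting dynamics is akin to a linked twist map \cite{BE}.

\begin{remark}
Our metrics have curvature of both signs and are not real analytic. The method does not decide whether the Euclidean stadium is non-QUE for every $t$, and it has no bearing on the Rudnick--Sarnak conjecture.
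\end{remark}

\section{The surfaces}\label{surfaces}
By a \emph{profile} we mean a smooth convex function $w$ on an interval $[0,\phi_*)$, with $w(0)=0$ and $w(\phi)>0$ for $\phi>0$, such that $\phi\log w(\phi)\to-\infty$ as $\phi\to0$. For large $\lambda$ define $r(\lambda)$ by $w(r(\lambda))=\lambda^{-2}$. Then $r(\lambda)$ decreases to zero, and the last condition on $w$ says that
\begin{equation}\label{rlog}
r(\lambda)\log\lambda\to\infty .
\end{equation}
For $w(\phi)=e^{-1/\phi^2}$ we have $r(\lambda)=(2\log\lambda)^{-1/2}$.

Let $C_0$ be the flat cylinder $(\RR/2\pi\ZZ)_s\times[-\ell,\ell]_y$, and call the circle $y=0$ its \emph{waist}. We write unit vectors as $(\sin\phi,\pm\cos\phi)$ with $|\phi|\le\pi/2$. They are \emph{vertical} if $\phi=0$ and \emph{horizontal} if $|\phi|=\pi/2$. A \emph{cap} is a disc of revolution that attaches smoothly to an end of $C_0$, and whose parallels strictly decrease in length towards the pole. By Clairaut's relation, a geodesic that enters a cap comes back with the same value of $\phi$. Vertical geodesics continue through the cap as meridians. The following lemma is proved in the appendix, by writing down the metric.

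\begin{lemma}\label{cap}
Let $w$ be a profile. For every sufficiently small $\ell>0$ there is a cap such that a geodesic crossing the waist towards the cap at the point $s$, with angle $\phi$, next crosses the waist at $s+\pi+D(\phi)$. Here $D$ is smooth and odd on $(-\pi/2,\pi/2)$, and
$$
D'>0\ \text{ for }\phi\ne0,\qquad D=\ell w\ \text{ for small }\phi\ge0,\qquad D'\cos^2\phi\ge2\ell\ \text{ for }\phi\ge\pi/4 .
$$
\end{lemma}

Fix such a cap, and choose $\phi_0\in(0,\pi/4]$ so that $D=\ell w$ on $[0,\phi_0]$. By convexity $D\le\phi D'$ there, and hence
\begin{equation}\label{small}
D'(\phi)\cos\phi>D(\phi)\sin\phi,\qquad0<\phi\le\phi_0 .
\end{equation}
Fix an even integer $n\ge2$, and any $R>0$ with
\begin{equation}\label{R}
3R<\min(\ell,\pi/n),\qquad4R<\inf_{\phi_0\le\phi<\pi/2}D'(\phi)\cos^2\phi .
\end{equation}

The $n$ points of the waist with $s\in(2\pi/n)\ZZ$ will be called \emph{centres}. Take two copies of $C_0$, slit both along the arcs $[4\pi i/n,(4i+2)\pi/n]$, $i\in\ZZ$, of the waist, and glue them crosswise along the slits. This gives a double cover of $C_0$, with four boundary circles and with a cone point of angle $4\pi$ over each centre. Replace the disc of radius $R$ about each cone point by the smooth disc
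\begin{equation}\label{disc}
d\varrho^2+k(\varrho)^2d\psi^2,\qquad0\le\varrho<\varrho_0,\quad\psi\in\RR/2\pi\ZZ .
\end{equation}
Here $k$ is any smooth odd function with $k'(0)=1$, with $k''>0$ on $(0,\varrho_0)$, and with $k(\varrho)=2(R+\varrho-\varrho_0)$ for $\varrho\ge\varrho_0$. We call these open discs \emph{scatterers}. Their curvature $-k''/k$ is negative for $0<\varrho<\varrho_0$. The result is a smooth surface $C$ of Euler characteristic $-n$. Outside the scatterers we keep using the coordinates of $C_0$, and we measure distances from a centre in $C_0$.

We close up $C$ in one of two ways.
\begin{itemize}
\item \emph{Type I.} Attach the cap to all four boundary circles. This gives an orientable surface $M$ of genus $n/2-1$. In this case we put $W=W^-=\emptyset$.
\item \emph{Type II.} Take $n=4$, and attach the cap to both ends of the first copy of $C_0$. Glue the other two boundary circles to a compact surface $W$ with no closed component. We require $W$ to consist of a flat cylindrical collar at each boundary circle, of any positive length, together with an open set $W^-$ on which the curvature is negative. Such surfaces are obtained by flattening the ends of a hyperbolic surface with geodesic boundary, as in \cite{D}.
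\end{itemize}

Let $\Omega\subset M$ be the union of $W^-$ and the scatterers. We identify $S^*M$ with the unit tangent bundle, and let $BB$ be the set of vectors tangent to vertical geodesics that never meet $\Omega$. It is a compact set of measure zero, made up of finitely many bands of closed geodesics. It is not empty, because it contains the vertical geodesic $\gamma$ through $s=-\pi/n$ in the first copy of $C_0$. Indeed, $\gamma$ always crosses the waist midway between two centres, and for Type II it crosses no slit.

We shall prove the following more precise form of the theorems.

\begin{theorem}\label{strong}
Let $M$ be any of the surfaces above. There are $c,A>0$ such that the following hold for all large $\lambda$.
\begin{enumerate}
\item[(i)] The geodesic flow of $M$ is Bernoulli.
\item[(ii)] Some interval $I_\lambda\subset[\lambda-A,\lambda+A]$ of length at most $A/\lambda$ contains at least $c\lambda r(\lambda)$ of the $\lambda_j$.
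\item[(iii)] Every orthonormal eigenbasis has a subsequence $(u_j)_{j\in\cJ}$ whose quantum limits are supported on $BB$, with $\#\{j\in\cJ\mid\lambda_j\le\lambda\}\ge c\lambda^2r(\lambda)$.
\end{enumerate}
For Type I, let $\iota$ be the isometry that reflects each copy of $C_0$ in its waist. Then (ii) and (iii) hold separately for the $\iota$-even and the $\iota$-odd eigenfunctions.
\end{theorem}

Theorem~\ref{main} is the case $w=e^{-1/\phi^2}$. For (a), take Type II and let $t$ be the length of one collar. For (b), take Type I with $n=2$. Then $M$ is a sphere, the fixed set of $\iota$ is a closed geodesic, and $M/\iota$ is a disc. Its billiard flow is a factor of the geodesic flow of $M$, and its Dirichlet and Neumann eigenfunctions are the odd and even eigenfunctions of $M$.

For Theorem~\ref{norate}, choose a continuous function $\varepsilon_*\ge\max(\varepsilon,1/\log\lambda)$ that decreases strictly to zero. By twice integrating a small enough smooth function, positive for $\phi>0$, we obtain a convex $w$ with $w(\sqrt{\varepsilon_*(\lambda)})\le\lambda^{-2}$. Then $r\ge\sqrt{\varepsilon_*}$, so $w$ is a profile and $r/\varepsilon\to\infty$. The first inequality follows from (iii). So does the second, if $f$ is supported in $\Omega$ and has nonzero mean. The third follows from (ii), since $\mu^2$ varies by only $O(1)$ over $I_{\lambda-A}$.

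\section{The main idea}
In the stadium, a trajectory at angle $\phi$ to the bouncing ball direction drifts sideways by a multiple of $\phi$ at each bounce, and a wave of frequency $\lambda$ following it picks up a phase of size $\lambda\phi^2$. So only angles $\phi\lesssim\lambda^{-1/2}$ resonate at a common frequency. Our cap is a lens that almost exactly cancels the drift across the cylinder, leaving only $D(\phi)=\ell w(\phi)$. Now all angles up to $r(\lambda)$ resonate together. They fill a set of measure comparable to $r(\lambda)$ in $S^*M$, and so they produce clusters of about $\lambda r(\lambda)$ eigenvalues.

Away from $BB$, very few geodesics come close to being periodic within a time $\delta\log\lambda$. It follows that this part of phase space carries total mass only $O(\lambda/\log\lambda)$ in each cluster. By \eqref{rlog}, most eigenfunctions in the cluster must concentrate on $BB$.

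If the cap cancelled the drift exactly for all small $\phi$, there would be an open set of periodic geodesics and the flow would not be ergodic. It matters that the remaining drift is nonzero and increases with $\phi$, as it does in free flight. Almost every geodesic is then carried to a scatterer, and the defocusing it suffers there is never undone by the caps. Since the caps leave no margin at all when $\phi=0$, this needs an exact computation. That is why the scatterers are rotationally symmetric and centred on the waist.

\section{The geodesic flow}\label{flow}
Let $\Phi_t$ be the geodesic flow. A tangent vector $\xi$ to $S^*M$, modulo the flow direction, is given by the data $(J,J')$ of a normal Jacobi field, where $J''=-KJ$ and $K$ is the curvature. In flat regions $J$ is an affine function of arclength.

Whenever a geodesic enters the open disc of radius $2R$ about a centre, it arrives along one straight line and leaves along another. The two lines coincide if it misses the scatterer. We call the points of these lines closest to the centre the \emph{entry mark} and the \emph{exit mark}, and we define $(J,J')$ at a mark by extending $J$ affinely along the line. The points where a geodesic enters or leaves $W$ also count as entry or exit marks.

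\begin{lemma}\label{shears}
\begin{enumerate}
\item[(a)] From the entry mark to the exit mark at a centre,
$$(J,J')\mapsto(J,J'+\kappa J),\qquad\kappa\ge0,$$
and $\kappa>0$ if the geodesic meets the scatterer.
\item[(b)] From an exit mark to a later entry mark, with no scatterer and no part of $W$ in between,
$$(J,J')\mapsto\pm(J+FJ',J'),\qquad F\ge0,$$
and $F>0$ unless this piece of geodesic is vertical.
\item[(c)] A geodesic that leaves a scatterer meets $\Omega$ again. A geodesic that leaves a disc of radius $2R$ later enters such a disc or $W^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The normal component $J_*=\frac12k(\varrho)\dot\varrho$ of the Killing field $\frac12\partial_\psi$ of \eqref{disc} is a Jacobi field. On both the incoming and the outgoing line it equals the signed distance from the mark. Hence the constant Wronskian $JJ_*'-J'J_*$ equals the value of $J$ at either mark. So the map preserves $J$ and fixes $(0,1)$, which gives the stated form. To find $\kappa$, start with $J=1$ and $J'=0$. Since $K\le0$, the function $J$ stays positive, and $\kappa=-\int KJ$.

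(b) If the geodesic is horizontal, or joins two discs without visiting a cap, then $F$ is the distance between the two marks, which is positive. Otherwise we may assume by symmetry that $0\le\phi<\pi/2$. Suppose that it visits $m\ge0$ caps. Project to $C_0$, unroll the cylinder, and reflect in the waist so that the geodesic always travels upwards. Its straight pieces then lie on the lines
$$
\tau\mapsto(s_i+\tau\sin\phi,\ \tau\cos\phi),\qquad s_i=s_0+i\pi+iD(\phi),\quad0\le i\le m .
$$
Varying $s_0$ and $\phi$, we find that on the $i$th line, up to a common sign,
$$
J=\cos\phi\,\delta s_0+\big(iD'(\phi)\cos\phi+\tau\big)\,\delta\phi,\qquad J'=\delta\phi .
$$
So the map has the stated form, with
$$
F=mD'\cos\phi+\tau_m-\tau_0,
$$
where $\tau_0$ and $\tau_m$ are the parameters of the two marks. The mark on the $i$th line that belongs to a centre $s_i^*$ satisfies
$$
\tau_i=(s_i^*-s_i)\sin\phi,\qquad|s_i^*-s_i|\cos\phi<2R .
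$$
A mark on $\partial W$ has $\tau_0=-\ell/\cos\phi$ or $\tau_m=\ell/\cos\phi$. If there is such a mark, then $F\ge(\ell-2R)/\cos\phi>0$.

We are left with the case where both marks belong to centres and $m\ge1$. Put $e=s_m^*-s_0^*-m\pi$. This lies in $(2\pi/n)\ZZ$, because $n$ is even, and
$$
F=mD'\cos\phi+(e-mD)\sin\phi,\qquad|e-mD|\cos\phi<4R .
$$
If $\phi\ge\phi_0$, then $F\ge D'\cos\phi-4R/\cos\phi>0$ by \eqref{R}. If $\phi\le\phi_0$, then $e>-4\sqrt2R>-2\pi/n$, which forces $e\ge0$. Therefore $F\ge m(D'\cos\phi-D\sin\phi)$, and we conclude by \eqref{small}.

(c) Consider discs of radius $R$ or $2R$, as appropriate. A horizontal geodesic leaving one of them runs into the next one along the waist. Any other geodesic that enters a collar crosses it and reaches $W^-$. If it never enters $W$ or a disc, then its crossing points $s_i$ form an orbit of the rotation by $D(\phi)$ of the circle $\RR/(2\pi/n)\ZZ$. The lines at angle $\phi$ that meet a disc correspond to an open subset of this circle containing $s_0$. Every orbit of a rotation is recurrent, so we have a contradiction.
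\end{proof}

Let $\cU\subset S^*M$ be the open set consisting of
\begin{itemize}
\item the vectors over the interior of $W$, and
\item the vectors at distance between $2R$ and $3R$ from a centre that have just left the disc of radius $2R$.
\end{itemize}
Over $\cU$ define $Q(\xi)=JJ'$, evaluated at the base point in the first case and at the exit mark in the second. This is a continuous field of indefinite quadratic forms. The maps in (a) and (b) increase $JJ'$ by $\kappa J^2$ and by $FJ'^2$, and in $W$ we have $(JJ')'=J'^2-KJ^2\ge0$. Hence the form
\begin{equation}\label{mono}
G_t(z)=Q\circ d\Phi_t-Q\quad\text{is nonnegative whenever }t\ge0\text{ and }z,\Phi_tz\in\cU .
\end{equation}
It is positive definite if the orbit segment meets $W^-$, or if it contains a step with $F>0$ followed by a step with $\kappa>0$.

We use the following local ergodic theorem of Katok \cite[Section~4]{K}; see also Burns and Gerber \cite{BG1}. Consider a smooth contact flow on a closed $3$-manifold. Let $Q$ be a continuous field of indefinite quadratic forms on the contact planes over a connected open set $U$, which does not decrease between visits to $U$. Suppose there is $c>0$ such that almost every $z\in U$ returns to $U$ at some times $t_-<0<t_+$ with
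$$
\pm\big(Q(d\Phi_{t_\pm}\xi)-Q(\xi)\big)\ge c|\xi|^2\quad\text{for all }\xi .
$$
Then $U$ lies, up to a null set, in a single ergodic component, and the flow on that component is Bernoulli.

\begin{proposition}\label{ergodic}
The geodesic flow of $M$ is Bernoulli.
\end{proposition}

\begin{proof}
Call $z\in\cU$ \emph{regular} if there are $t,t'>0$, with $\Phi_tz$ and $\Phi_{-t'}z$ in $\cU$, such that $G_t(z)$ and $G_{t'}(\Phi_{-t'}z)$ are positive definite. This is an open condition. By \eqref{mono} and Poincar\'e recurrence, Katok's theorem applies to a small ball about each regular point. So each connected open set of regular points lies in one ergodic component.

All vectors over $W^-$ are regular. The rays leaving a given scatterer form an annulus. By Lemma~\ref{shears}, the forward condition can fail on such a ray only if it is vertical, next meets $\Omega$ in a scatterer, and leaves that scatterer vertically as well. The vertical rays form finitely many segments in the annulus, and a variation along one of these has $J\ne0$ and $J'=0$. After the next scatterer it has $J'\ne0$, which means that the outgoing direction has nonzero derivative. Hence the forward condition fails on at most countably many rays. The same holds for the backward condition, by time reversal. A countable set does not disconnect an annulus, so the rays leaving one scatterer lie in one ergodic component.

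Neighbouring scatterers are joined by an open set of nearly horizontal geodesics. Each component of $W^-$ is joined to a scatterer by an open set of nearly vertical ones. So almost all geodesics that meet $\Omega$ belong to the same ergodic component.

A geodesic that never meets $\Omega$ is either horizontal, or it crosses the waist along an orbit of the rotation by $\pi+D(\phi)$ that is not dense. In the second case $D(\phi)/\pi$ is rational. As $D$ is strictly increasing, this happens for only countably many $\phi$. So these geodesics form a null set.
\end{proof}

We also need to know that almost periodic points are rare away from $BB$. Put
$$
\mathcal R(t_0,T,\beta)=\{z\in S^*M\mid\dist(\Phi_tz,z)\le\beta\text{ for some }t\in[t_0,T]\}.
$$

\begin{proposition}\label{recur}
For each compact set $V\subset S^*M\setminus BB$ there are $t_0$ and $C$ such that
\begin{equation}\label{rec}
|V\cap\mathcal R(t_0,T,\beta)|\le Ce^{CT}\beta\qquad\text{for all }T\ge t_0,\ \beta>0 .
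\end{equation}
\end{proposition}

\begin{proof}
It is enough to prove \eqref{rec} for a small neighbourhood $V$ of each $z_0\notin BB$, and we may assume that $\beta$ is small. Each derivative of $\Phi_t$ grows at most exponentially in $t$. In particular,
\begin{equation}\label{transport}
\Phi_\sigma\big(\mathcal R(t_0,T,\beta)\big)\subset\mathcal R(t_0,T,Ce^{C|\sigma|}\beta),
\end{equation}
so we may replace $z_0$ by any point of its orbit.

\emph{Case 1: the orbit meets $\cU$.} Take $z_0\in\cU$. There is $\tau>0$ with $\Phi_\tau z_0\in\cU$ and $G_\tau(z_0)\ne0$. This is clear over $W$. Elsewhere it follows from Lemma~\ref{shears}, since the geodesic either is not vertical or meets $\Omega$. By \eqref{mono} there are $c>0$ and a neighbourhood $U$ of $z_0$ such that $\|G_t(z)\|\ge c$ whenever $t\ge\tau$ and $z,\Phi_tz\in U$.

Take $U$ to be a flow box, with transversal coordinates $p:U\to\RR^2$, and put $H_t=p\circ\Phi_t-p$ on $U\cap\Phi_{-t}U$. As $Q$ is continuous, after shrinking $U$ we have
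$$
\|dH_t\|\ge c'>0,\qquad t\ge\tau .
$$
Let $V\Subset V'\Subset U$ be neighbourhoods of $z_0$, and let $t_0=\tau+1$. Since $p$ is constant along the flow, there is a fixed small $\eta>0$ with the following property: for each $z\in V\cap\mathcal R(t_0,T,\beta)$ there is $t\in\eta\ZZ\cap[\tau,T]$ with $\Phi_tz\in V'$ and $|H_t(z)|\le C\beta$.

Fix such a $t$, and cover $V$ by $O(e^{3C_1T})$ balls of radius $e^{-C_1T}$, with $C_1$ large. On a ball containing such a point $z$, the map $H_t$ is defined and its second derivatives are $O(e^{CT})$. So one partial derivative of one of its components is bounded away from zero on the whole ball. The part of the ball where $|H_t|\le C\beta$ therefore has measure $O(\beta e^{-2C_1T})$. Summing over the balls and over $t$ gives \eqref{rec}.

\emph{Case 2: the orbit does not meet $\cU$.} Then it avoids $\overline\Omega$, and it is not vertical. So the Clairaut integral satisfies $|\sin\phi|\ge c_0>0$ on a small neighbourhood $V$. Let $V_1$ be the compact set of unit vectors over $\partial\Omega$ with $|\sin\phi|\ge c_0$. By Case~1, \eqref{rec} holds for a neighbourhood of $V_1$. An orbit from $V$ that reaches $\overline\Omega$ before time $T$ passes through $V_1$, so it lies in this neighbourhood at one of $O(T)$ equally spaced times. By \eqref{transport}, such points of $\mathcal R(t_0,T,\beta)$ have measure at most $Ce^{CT}\beta$.

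It remains to consider $z\in V$ such that $\dist(\Phi_tz,z)\le\beta$ for some $t\in[t_0,T]$, and whose orbit avoids $\overline\Omega$ up to time $t$.

If $z_0$ is not horizontal, we may take it to lie over the waist. For $t_0$ large, the orbit of $z$ visits $m$ caps with $1\le m\le CT$, and $\dist(mD(\phi),\pi\ZZ)\le C\beta$. Since $D'$ is bounded above and below on $V$, these points have measure $O(T\beta)$.

If $z_0$ is horizontal and $V$ is small, the orbit of $z$ cannot reach the waist without meeting a scatterer. So it stays in one end, which is a surface of revolution whose parallels do not increase in length. The distance $y$ from the waist is then concave along the orbit. Both $y$ and $\dot y$ change by $O(\beta)$ between times $0$ and $t\ge1$, so $\dot y(0)=O(\beta)$. These points have measure $O(\beta)$.
\end{proof}

\section{Proof of Theorem~\ref{strong}}\label{proof}
Part (i) is Proposition~\ref{ergodic}. Write $P=\sqrt\Delta$ and $U(t)=e^{-itP}$.

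\subsection*{The clusters}
Let $L$ be the length of the closed geodesic $\gamma$, and let $q$ be the number of caps it visits in one period. Use the flat coordinates $x=(s,y)$ near a point of $\gamma$ with $y=\ell/2$ at which $\gamma$ travels upwards, and write covectors as $\xi=|\xi|(\sin\phi,\cos\phi)$.

For small $\phi$, a geodesic starting there misses $\Omega$ for one period. It comes back to its initial height with the same direction, and with $s$ increased by $qD(\phi)$. The time $\tau(\phi)$ that this takes satisfies $\tau(0)=L$ and, by the first variation formula, $\tau'=qD'\sin\phi$. Thus
$$
\Phi_L(x,\xi)=(x+d(\phi),\xi),\qquad d(\phi)=(qD(\phi),0)+(L-\tau(\phi))(\sin\phi,\cos\phi).
$$
We have $\xi\cdot d'(\phi)=0$, so $d=\nabla\theta$, where $\theta(\xi)=\xi\cdot d(\phi)$. Since $D$ is increasing,
\begin{equation}\label{theta}
|\theta(\xi)|\le C|\xi|\,w(|\phi|).
\end{equation}

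By \cite[Section~1]{DG}, $U(L)$ is a Fourier integral operator associated with $\Phi_L$. Because the subprincipal symbol of $P$ vanishes, its principal symbol is the canonical half-density on the graph times a locally constant Maslov factor. So, microlocally near our covector, its kernel is
\begin{equation}\label{fio}
(2\pi)^{-2}\int e^{i((x-x')\cdot\eta-\theta(\eta))}\big(\omega+a(x,\eta)\big)\,d\eta,
\end{equation}
where $\omega$ is a constant of modulus one and $a$ is a symbol of order $-1$.

Fix $\chi\in C_c^\infty$ with $\|\chi\|_{L^2}=1$, supported in a small neighbourhood of our point, and put
$$
v_\xi(x)=\chi(x)e^{ix\cdot\xi},\qquad\xi\in\Gamma_\lambda=\big\{\,\big||\xi|-\lambda\big|\le1,\ |\phi|\le r(\lambda)/2\,\big\}.
$$
The Fourier transform of $v_\xi$ has norm $O(\lambda^{-\infty})$ outside the set $|\eta-\xi|\le\lambda^{1/2}$. On that set the angle of $\eta$ is at most $r(\lambda)$, by \eqref{rlog}. So $\theta(\eta)=O(\lambda^{-1})$ there, by \eqref{theta} and the definition of $r(\lambda)$. Using \eqref{fio}, and the fact that $(\Delta-\lambda^2)v_\xi=O(\lambda)$, we obtain
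\begin{equation}\label{quasi}
\|(U(L)-\omega)v_\xi\|\le C/\lambda,\qquad\|(P-\lambda)v_\xi\|\le C .
\end{equation}
By the spectral theorem, if $A_1$ is large then at least half of $\|v_\xi\|^2$ comes from frequencies in
$$
\Sigma_\lambda=\big\{\mu\mid|\mu-\lambda|\le A_1,\ |e^{-iL\mu}-\omega|\le A_1/\lambda\big\}.
$$
The area of $\Gamma_\lambda$ is $2\lambda r(\lambda)$. Integrating over $\xi$ and applying Plancherel's theorem to $\chi u_j$, we get
$$
\lambda r(\lambda)\le\sum_{\lambda_j\in\Sigma_\lambda}\int_{\Gamma_\lambda}|\langle u_j,v_\xi\rangle|^2\,d\xi\le(2\pi)^2\|\chi\|_\infty^2\ \#\{j\mid\lambda_j\in\Sigma_\lambda\}.
$$
The set $\Sigma_\lambda$ is a union of boundedly many intervals of length $O(1/\lambda)$, and so one of them satisfies (ii).

For Type I, the support of $\chi$ is disjoint from its image under $\iota$. So the even and odd parts of $v_\xi$ have norm $1/\sqrt2$. They also satisfy \eqref{quasi}, and the same argument proves (ii) for each parity.

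\subsection*{The mass away from $BB$}
Fix a linear quantization $b\mapsto\Op(b)$, defined using finitely many charts, that takes real functions $b\in C^\infty(S^*M)$ to pseudodifferential operators of order zero microsupported in $\supp b$. We need three standard estimates. For some integer $m$ and constant $C$,
\begin{gather}
\|\Op(b)^*\Op(b)-\Op(b^2)\|_{L^2\to H^1}\le C\|b\|_{C^m}^2,\label{calc}\\
\sum_{|\lambda_j-\lambda|\le1}\|\Op(b)u_j\|^2\le C\lambda\int_{S^*M}b^2+C\|b\|_{C^m}^2,\qquad\lambda\ge1,\label{weyl}
\end{gather}
and, if $\Phi_t(\supp b)\cap\supp b=\emptyset$,
\begin{equation}\label{egorov}
\|\Op(b)U(\pm t)\Op(b)^*\|_{\tr}\le Ce^{C|t|}\|b\|_{C^m}^2 .
\end{equation}
The first is the symbol calculus, and the second is the local Weyl law \cite[Section~29.1]{Ho}. In both, the remainder is controlled by finitely many derivatives of $b$. The third follows from Egorov's theorem with its usual exponential bounds; see \cite{BR} and \cite[Chapter~11]{Zw}. Indeed, solving the first three transport equations shows that the operator maps $L^2$ to $H^3$ with the stated bound, and on a surface the inclusion $H^3\subset L^2$ is of trace class.

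\begin{proposition}\label{upper}
If $b\in C^\infty(S^*M)$ is real and $\supp b\cap BB=\emptyset$, then for large $\lambda$,
$$
\sum_{|\lambda_j-\lambda|\le1/\log\lambda}\|\Op(b)u_j\|^2\le C_b\,\frac\lambda{\log\lambda}.
$$
\end{proposition}

\begin{proof}
Define $\beta$ by $\beta^{2m+3}=\lambda^{-1/2}$. Let $T=\delta\log\lambda$, where $\delta\in(0,1)$ is so small that each factor $e^{CT}$ below is at most $\beta^{-1/2}$. Using a partition of unity, write $b^2=\sum_\nu b_\nu^2$ with $O(\beta^{-3})$ terms. Here $\supp b_\nu\subset\supp b$ has diameter at most $\beta$, and $\|b_\nu\|_{C^m}\le C\beta^{-m}$. Thus $\sum_\nu\|b_\nu\|_{C^m}^2\le C\lambda^{1/2}$. Put $B_\nu=\Op(b_\nu)$. By \eqref{calc},
\begin{equation}\label{sum}
\sum_\nu\|B_\nu u_j\|^2=\|\Op(b)u_j\|^2+O\big(\lambda^{1/2}(1+\lambda_j)^{-1}\big).
\end{equation}
A unit interval at $\mu$ contains $O(1+\mu)$ frequencies. So it is enough to prove the proposition with $\sum_\nu\|B_\nu u_j\|^2$ in place of $\|\Op(b)u_j\|^2$.

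Let $t_0$ be given by Proposition~\ref{recur} for $V=\supp b$. Call $\nu$ \emph{recurrent} if $\Phi_t(\supp b_\nu)$ meets $\supp b_\nu$ for some $t\in[t_0,T]$. In that case $\supp b_\nu\subset\mathcal R(t_0,T,Ce^{CT}\beta)$. By \eqref{weyl} and \eqref{rec}, the recurrent indices together contribute at most
$$
C\lambda e^{CT}\beta+C\lambda^{1/2}=o(\lambda/\log\lambda).
$$

For the other indices, choose a Schwartz function $\rho\ge0$ with $\rho\ge1$ on $[-1,1]$ and $\supp\hat\rho\subset[-1,1]$. The contribution of $\nu$ is at most
$$
\sum_j\rho\big(T(\lambda_j-\lambda)\big)\|B_\nu u_j\|^2=\frac1{2\pi T}\int\hat\rho(t/T)\,e^{-it\lambda}\tr\big(B_\nu U(-t)B_\nu^*\big)\,dt,
$$
where the trace is understood as a distribution in $t$. Split the integral using a fixed cutoff $\zeta\in C_c^\infty(\RR)$ that equals $1$ near $[-t_0,t_0]$. By \eqref{egorov}, the parts containing $1-\zeta$ add up to $O(e^{CT}\lambda^{1/2})$, which is $o(\lambda/\log\lambda)$. The functions $\zeta(t)\hat\rho(t/T)$ are bounded in $C_c^\infty(\RR)$, so the parts containing $\zeta$ add up to at most
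$$
\frac CT\sum_j(1+|\lambda_j-\lambda|)^{-10}\sum_\nu\|B_\nu u_j\|^2 .
$$
By \eqref{sum} this is $O(\lambda/T)$.
\end{proof}

\subsection*{Conclusion}
Choose functions $b_1,b_2,\dots$, supported away from $BB$, such that the sets $\{b_i=1\}$ cover $S^*M\setminus BB$. By (ii) and Proposition~\ref{upper}, the average of $\|\Op(b_i)u_j\|^2$ over the indices $j$ with $\lambda_j\in I_\lambda$ is at most
$$
\frac{C_i}{r(\lambda)\log\lambda},
$$
and this tends to zero by \eqref{rlog}. If $i(\lambda)\to\infty$ slowly enough, the average of $\sum_{i\le i(\lambda)}\|\Op(b_i)u_j\|^2$ also tends to zero. Let $\cJ_\lambda$ be the set of those $j$ for which this sum is at most twice its average. It contains at least half of the cluster, so $\#\cJ_\lambda\ge\frac c2\lambda r(\lambda)$.

Let $\cJ$ be the union of the sets $\cJ_\lambda$ over all large $\lambda\in(2A+1)\NN$. These sets are disjoint and $r$ is decreasing, so $\#\{j\in\cJ\mid\lambda_j\le\lambda\}\ge c'\lambda^2r(\lambda)$. Every quantum limit $\mu$ along $\cJ$ has $\int b_i^2\,d\mu=0$ for all $i$, and is therefore supported on $BB$. The same argument applies within each parity. This proves (iii) and completes the proof of Theorem~\ref{strong}.

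\section*{Appendix. Construction of the cap}
We prove Lemma~\ref{cap} by Abel inversion, as in the classical construction of Zoll surfaces of revolution \cite[Chapter~4]{Bes}. We look for the cap in the form
\begin{equation}\label{metric}
g=\frac{(1+\ell\alpha(x))^2}{(1+x^2)^2}\,dx^2+\frac{ds^2}{1+x^2},\qquad0<x\le\infty .
\end{equation}
For $\alpha=0$ this is a round hemisphere, with $x$ the tangent of the latitude.

Let $0<\phi<\pi/2$ and $p=\cot\phi$. By Clairaut's relation, a geodesic entering at angle $\phi$ turns round at $x=p$, and along it $|ds/dx|=(1+\ell\alpha)(p^2-x^2)^{-1/2}$. The two crossings of the flat part add $2\ell/p$ to $s$. Between consecutive crossings of the waist, $s$ therefore increases by $\pi+\ell h(p)$, where
\begin{equation}\label{abel}
h(p)=\frac2p+2\int_0^p\frac{\alpha(x)\,dx}{\sqrt{p^2-x^2}}=\frac2p+2\int_0^{\pi/2}\alpha(p\sin\vartheta)\,d\vartheta .
\end{equation}

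Fix a smooth, positive, nonincreasing function $\alpha_0$ on $(0,\infty)$ that equals $1/(x\log^2x)$ for $x\le1/10$. Let $h_0$ be given by \eqref{abel} with $\alpha=\alpha_0$. It is smooth and positive, and $h_0'\le-2/p^2$. Now let $h$ be any smooth function on $(0,\infty)$ with $h'<0$ such that
$$
h=h_0\ \text{ on }(0,1],\qquad h(\cot\phi)=w(\phi)\ \text{ for small }\phi>0,
$$
and define
$$
\alpha(x)=\frac1\pi I'(x),\qquad I(x)=\int_0^x\frac{p\,h(p)\,dp}{\sqrt{x^2-p^2}} .
$$
The term $2/p$ contributes only a constant to $I$. So Abel's inversion formula shows that $\alpha$ solves \eqref{abel} and equals $\alpha_0$ on $(0,1]$. It is smooth on $(0,\infty)$, because $h-h_0$ is smooth and vanishes near $0$. We check the two ends.

\emph{The pole.} Put $u=1/x$. Let $\chi$ be a smooth even function, supported in $(-1,1)$ and equal to $1$ near $0$, and split $I$ using $\chi(p/x)$. Since $w$ vanishes to infinite order at $0$, the function $h$ and all its derivatives decrease rapidly at infinity. Substituting $p=xv$, we see that the same holds for the part of $I$ containing $1-\chi$. The other part is
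$$
u\int_0^\infty\frac{\chi(pu)}{\sqrt{1-p^2u^2}}\,p\,h(p)\,dp,
$$
which is a smooth odd function of $u$. Hence $\alpha=-\pi^{-1}u^2\,dI/du$ is $u^2$ times a smooth even function of $u$. Now $(u,s)$ are polar coordinates at the pole of the round hemisphere, and \eqref{metric} differs from the round metric by a smooth even function of $u$ times $(u\,du)^2$. So $g$ is smooth at the pole. We also see that $\alpha$ is bounded below, so that $1+\ell\alpha>0$ for small $\ell$.

\emph{The boundary.} Near $x=0$ put $x=e^{-1/v}$, so that $\alpha\,dx=dv$. Then
$$
g=\frac{(\ell+x'(v))^2}{(1+x(v)^2)^2}\,dv^2+\frac{ds^2}{1+x(v)^2}.
$$
Setting $x(v)=0$ for $v\le0$ extends this smoothly by the flat metric $\ell^2dv^2+ds^2$. So the cap attaches smoothly to $C_0$, with $y=\ell(1+v)$.

Finally, $D(\phi)=\ell h(\cot\phi)$ for $\phi>0$. This equals $\ell w(\phi)$ for small $\phi$, so its odd extension is smooth. Also $D'=-\ell h'(p)/\sin^2\phi$ is positive, and for $p\le1$ it is at least $2\ell/(p^2\sin^2\phi)=2\ell/\cos^2\phi$. This proves Lemma~\ref{cap}.

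\end{document}
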